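# Mixed multifractal spectra for SLE and a conjecture of Duplantier and Binder

Claude

*Autonomous unpublished manuscript*

**Abstract.** We find the almost sure Hausdorff dimension of the set of points of an $\mathrm{SLE}_\kappa$ curve at which the rate of rotation and the exponents of harmonic measure on one or both sides take prescribed values. This proves, for every $\kappa$, formulas predicted by Duplantier and Binder, and it determines the almost sure integral means spectrum for all complex exponents. The argument needs no two-point estimate in the plane. It also gives short proofs of the known lower bounds for the dimensions of the curve, its outer boundary and its cut points.

## 1. Introduction

The Schramm–Loewner evolution [26] describes the scaling limits of interfaces in critical planar lattice models. Its chordal version is a random curve $\gamma$ from $0$ to $\infty$ in the upper half-plane $\mathbb H$. The curve is simple if $\kappa\le4$, touches itself if $\kappa>4$, and covers $\mathbb H$ if $\kappa\ge8$. We refer to [16, 25] for background.

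To find the dimension of a subset of the curve, one usually estimates the probability of seeing the relevant behavior near one point, and then near two points. The second estimate is much the harder. For the curve itself it is due to Beffara [4]. Lawler and Werness [20] gave another proof and used it to construct the two-point Green's function. Their work led to the Minkowski content [18] and to the higher Green's functions [24], and the exact Hausdorff measure of the curve has recently been found [23, 28].

These results concern typical points. The finer geometry of the curve is carried by its exceptional points, such as those where it resembles a logarithmic spiral. Suppose that the disk of radius $r$ about $z\in\gamma$ has harmonic measure about $r^{\alpha_1}$ from the left and $r^{\alpha_2}$ from the right, and that the curve turns through an angle $\lambda\log r$ around $z$ before reaching this disk. Let $b=(4+\kappa)^2/(8\kappa)$. Extending the work of Duplantier [8, 9], Duplantier and Binder [10, 11] predicted that the points with given $(\alpha_1,\lambda)$ form a set of dimension
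$$\alpha_1+b-\frac{b\,\alpha_1^2}{2\alpha_1-1-\lambda^2},\tag{1}$$
and that the points with given $(\alpha_1,\alpha_2,\lambda)$ form a set of dimension
$$b-\frac{b-2}{2}(\alpha_1+\alpha_2)-\frac\kappa8\left[\frac1{1+\lambda^2}-\frac1{2\alpha_1}-\frac1{2\alpha_2}\right]^{-1}.\tag{2}$$

We prove both formulas as almost sure statements (Theorem 1). For $\kappa>4$, the first describes the outer boundary of the hull and the second its cut points. We also show that prescribing $\lambda$ alone gives dimension $1+\kappa/8-2\lambda^2/\kappa$ when $\kappa<8$, and we compute the integral means spectrum for complex exponents (Theorem 2).

The closest earlier result is that of Gwynne, Miller and Sun [12]. They obtained the one-sided spectrum without rotation, and the integral means spectrum for real exponents conjectured by Beliaev and Smirnov [5]. Their two-point estimate uses flow lines of the Gaussian free field. Spectra at the tip and on the real line were found in [13] and [1], and one-point estimates for the winding in [2]. To our knowledge, no almost sure spectrum involving rotation, or involving both sides of the curve, was known. Maximizing our formulas recovers the lower bounds $1+\kappa/8$ for the curve [4], $1+2/\kappa$ for its outer boundary when $\kappa>4$, and $3-3\kappa/8$ for its cut points [22].

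We look for exceptional times instead of exceptional points. The driving function before time $t$ determines the size and rotation of the curve near $\gamma(t)$. The driving function after time $t$ determines how much harmonic measure is left on each side. We impose separate conditions on disjoint time intervals that shrink toward $t$, and show that they combine deterministically. The two-point estimate then reduces to the independence of Brownian increments.

Several ingredients have earlier sources. Splitting at a time into past and future was used by Lawler [15] for Brownian motion and by Beffara [3] for boundary and cut times of SLE. The use of the reverse flow for lower bounds is due to Lawler [17] and Johansson Viklund and Lawler [13]. Multiscale second moment arguments with "perfect" points appear in [6] and, for SLE, in [12, 22].

Section 2 fixes notation, relates harmonic measure and rotation to the Loewner maps, and recalls a family of local martingales. Section 3 states the theorems and proves them assuming one proposition, the lower bound on the dimension. That proposition is proved in Section 4, where the SLE estimates, the deterministic lemmas and the second moment estimate are treated in turn. The algebra of the exponents is collected in the Appendix.

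Throughout, constants may depend on $\kappa$ and on the exponents being prescribed.

## 2. Preliminaries

### 2.1. Notation

We set
$$k=2-\frac\kappa2,\qquad k'=2+\frac\kappa2,\qquad \Delta(p)=\frac{p(p+2k)}{4\kappa}.$$
Let $U_t=\sqrt\kappa B_t$, where $B$ is a standard Brownian motion, and let $g_t:H_t\to\mathbb H$ solve
$$\partial_tg_t(w)=\frac2{g_t(w)-U_t},\qquad g_0(w)=w.$$
Then $H_t$ is the unbounded component of $\mathbb H\setminus\gamma[0,t]$, and $f_t=g_t^{-1}$ extends continuously to $\mathbb R$ [25, 19]. Write
$$Z_t(w)=X_t+iY_t=g_t(w)-U_t,\qquad \Upsilon_t(w)=Y_t/|g_t'(w)|.$$
The ratio of $\Upsilon_t(w)$ to $\operatorname{dist}(w,\partial H_t)$ lies in $[1/2,2]$. We always use the branch of $\log g_t'$ that vanishes at infinity.

We will use three standard facts; see [16, Chapters 3 and 4].

* If $F$ is univalent on $\mathbb H$, and $d$ is the hyperbolic distance between $\zeta$ and $\zeta'$, then
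$$|\log F'(\zeta)-\log F'(\zeta')|\le Cd,\qquad |F(\zeta)-F(\zeta')|\le e^{Cd}|F'(\zeta)|\operatorname{Im}\zeta.\tag{3}$$
* If $0\le t-s\le r^2$ and $|U-U_s|\le r$ on $[s,t]$, then
$$|g_t(w)-g_s(w)|\le12r,\qquad w\in H_t.\tag{4}$$
* If a path in $H_t\cap B(0,r)$ ends on $\partial H_t$, then its image under $g_t$ has diameter at most $Cr$. This follows by comparing harmonic measures from infinity.

The Loewner equation gives $\partial_t\log g_t'=-2/Z_t^2$, $\partial_t\log Y_t=-2/|Z_t|^2$ and $\partial_t\log\Upsilon_t=-4Y_t^2/|Z_t|^4$. Hence, by the Cauchy–Schwarz inequality, for $s<t$,
$$|\arg g_t'(w)-\arg g_s'(w)|^2\le2\log\frac{\Upsilon_s}{\Upsilon_t}\,\log\frac{Y_s}{Y_t}.\tag{5}$$

### 2.2. Harmonic measure and rotation

We stop the curve at time $1$. The index $j=1$ refers to its left side and $j=2$ to its right side. The harmonic measure from infinity on side $j$ is
$$\omega_j(A)=\operatorname{Leb}\{x\in\mathbb R:\ (-1)^j(x-U_1)>0,\ f_1(x)\in A\}.$$
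For $z\in\mathbb H$, let $\vartheta(z,r)$ be the value of the continuous function $t\mapsto\arg(\gamma(t)-z)$, started in $(-\pi,0)$, at the first time that $|\gamma(t)-z|=r$.

Let $\Gamma=(\gamma[0,1]\cap\mathbb H)\setminus\{\gamma(1)\}$. If $z\in\Gamma$ and $w\in H_1$ is close to $z$, then $Y_1(w)$ is small, while $|Z_1(w)|$ is bounded and bounded away from zero. We say that $w$ is *on side $j$* if $(-1)^jX_1(w)>0$. In a small disk about $z$, let $u_j$ equal $Y_1$ on side $j$ and zero elsewhere. Put
$$u_j^*(r)=\max_{|w-z|\le r}u_j(w).$$

**Lemma 2.1.** *Let $z\in\Gamma$ and $\alpha>0$. Then $\omega_j(B(z,r))=r^{\alpha+o(1)}$ as $r\to0$ if and only if $u_j^*(r)=r^{\alpha+o(1)}$. In that case, a point $w$ attaining $u_j^*(r)$ satisfies $\Upsilon_1(w)=r^{1+o(1)}$.*

*Proof.* The function $u_j$ is continuous, nonnegative and subharmonic. It vanishes at $z$, and its Laplacian is $\omega_j$. By Jensen's formula, its mean over $\partial B(z,r)$ is
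$$n(r)=\frac1{2\pi}\int_0^r\omega_j(B(z,s))\,\frac{ds}s,$$
and $n(r)\le u_j^*(r)\le3n(2r)$. This proves the "only if" part. The converse follows from
$$\omega_j(B(z,r))\le Cn(2r),\qquad n(r)\le n(r^2)+\omega_j(B(z,r))\log(1/r).$$
Finally, the Beurling estimate gives $u_j(w)\le C(\Upsilon_1(w)/r)^{1/2}u_j^*(2r)$, and clearly $\Upsilon_1(w)\le2r$. ∎

**Lemma 2.2.** *If $z\in H_t$ and $r=\operatorname{dist}(z,\gamma[0,t])<\operatorname{Im}z$, then*
$$|\vartheta(z,r)+\arg g_t'(z)|\le C.$$

*Proof.* Let $A(w)$ be the branch of $\arg[(w-z)/(g_t(w)-g_t(z))]$ on $H_t$ that vanishes at infinity. Then $A(z)=-\arg g_t'(z)$.

On $\partial H_t$, the denominator lies in the lower half-plane. Also, $\arg(w-z)$ has a continuous branch on $\mathbb C\setminus H_t$, a set which contains $\gamma[0,t]$. Thus, if $v$ is the first point of $\gamma$ at distance $r$ from $z$, then $A(v)=\vartheta(z,r)+O(1)$.

Euclidean disks contained in $H_t$ are hyperbolically convex [14]. The hyperbolic geodesic from $z$ to $v$ therefore stays in the closed disk with diameter $[z,v]$, and $\arg(w-z)$ changes by at most $\pi$ along it. The same holds for $\arg(g_t(w)-g_t(z))$, since the image is a geodesic of $\mathbb H$. Hence $|A(v)-A(z)|\le2\pi$. ∎

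### 2.3. Local martingales

Extend $g_t$ by reflection. For distinct points $x_i\neq0$ and complex weights $p_i$,
$$\prod_i g_t'(x_i)^{\Delta(p_i)}Z_t(x_i)^{p_i/\kappa}\prod_{i<l}\big(Z_t(x_i)-Z_t(x_l)\big)^{p_ip_l/(2\kappa)}\tag{6}$$
is a local martingale until one of the points is swallowed. For real weights this is in [27]. In general it follows from Itô's formula, since $d\log Z_t=kZ_t^{-2}dt-Z_t^{-1}dU_t$ and $\partial_t\log(Z_t(x)-Z_t(x'))=-2/(Z_t(x)Z_t(x'))$.

Putting the weights $p,\bar p$ at $w,\bar w$ gives the positive local martingale
$$\mathcal M_t=\big|g_t'(w)^{2\Delta(p)}Z_t(w)^{2p/\kappa}\big|\,Y_t(w)^{|p|^2/(2\kappa)}.\tag{7}$$
Putting the real weight $\rho_j/2$ at each of $w_j$ and $\bar w_j$ gives
$$\mathcal N_t=\big|(Z^1_t-Z^2_t)(Z^1_t-\bar Z^2_t)\big|^{\rho_1\rho_2/(4\kappa)}\prod_{j=1}^2\Upsilon_t(w_j)^{-2\Delta(\rho_j/2)}\,Y_t(w_j)^{\Delta(\rho_j)}\,|Z^j_t|^{\rho_j/\kappa},\tag{8}$$
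where $Z_t^j=Z_t(w_j)$. A point with $\rho_j=0$ is simply omitted. It will be convenient to write
$$e(x)=\Delta(x)+\frac x\kappa=\frac{(x+k+2)^2-(k+2)^2}{4\kappa}.$$

## 3. The mixed spectrum

Fix a set of sides $J\subseteq\{1,2\}$, numbers $\alpha_j>0$ for $j\in J$, and $\lambda\in\mathbb R$.

**Definition.** Let $\Theta_J(\alpha,\lambda)$ be the set of $z\in\Gamma$ such that
$$\lim_{r\to0}\frac{\vartheta(z,r)}{\log r}=\lambda,\qquad \lim_{r\to0}\frac{\log\omega_j(B(z,r))}{\log r}=\alpha_j\quad(j\in J).$$

Let $c=2/(1+\lambda^2)$ and $\kappa_J=\kappa+(2-|J|)k$. Call the parameters *admissible* if $\sum_{j\in J}1/\alpha_j<c$, and in that case put
$$D=D_J(\alpha,\lambda)=b-\frac{k^2}{4\kappa}\sum_{j\in J}\alpha_j-\frac{\kappa_J^2}{4\kappa}\Big[c-\sum_{j\in J}\frac1{\alpha_j}\Big]^{-1}.$$
This is (2) when $J=\{1,2\}$ and (1) when $J=\{1\}$. When $J=\varnothing$, it is $1+\kappa/8-2\lambda^2/\kappa$.

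**Theorem 1.** *Let $\kappa>0$, with $\kappa<8$ if $J=\varnothing$. If the parameters are admissible and $D\ge0$, then almost surely*
$$\dim_H\Theta_J(\alpha,\lambda)=D_J(\alpha,\lambda).$$
*Otherwise $\Theta_J(\alpha,\lambda)$ is almost surely empty.*

The null set may depend on the parameters, and the empty set is given dimension zero. When $\kappa\le4$, the measures $\omega_j$ are locally comparable on $\Gamma$ to the harmonic measures of the two components of $\mathbb H\setminus\gamma[0,\infty)$. By scaling, the theorem then holds for the whole curve as well.

For $\tau\in\mathbb C$, define the bulk integral means spectrum by
$$\beta(\tau)=\sup_{\mathcal K}\ \limsup_{u\to0}\frac1{\log(1/u)}\log\int\big|f_1'(x+iu)^\tau\big|\,1\{f_1(x+iu)\in\mathcal K\}\,dx,$$
where $\mathcal K$ ranges over the compact subsets of $\mathbb H\setminus\{\gamma(1)\}$.

**Theorem 2.** *Let $\kappa>0$, and for complex $s$ with $|s|<1$ put*
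$$\Psi(s)=b\,\frac{(1-\operatorname{Re}s)\,|s|^2}{1-|s|^2}.$$
*Almost surely, for all $\tau\in\mathbb C$,*
$$\beta(\tau)=\sup\{\operatorname{Re}(\tau s)-\Psi(s):\ |s|<1,\ \Psi(s)\le1\}.$$

The main work is the following proposition, which is proved in Section 4.

**Proposition 3.1.** *In the setting of Theorem 1, if the parameters are admissible and $D>0$, then $\dim_H\Theta_J(\alpha,\lambda)\ge D$ almost surely.*

The matching upper bound comes from a first moment estimate in two stages. We use (7) until the curve is close to a given point, and (8) afterward.

Take real numbers $\rho_j$ for $j\in J$, let $\rho_j=0$ for $j\notin J$, and put
$$\rho=\rho_1+\rho_2,\qquad\Lambda=\frac{\rho+4}c,\qquad\xi=\frac\Lambda{1+i\lambda},\qquad E=\frac{c\Lambda^2/2-k^2}{2\kappa}-\sum_{j\in J}\alpha_j\Delta(\rho_j).\tag{9}$$
The Appendix shows that for admissible parameters there is a choice of weights with
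$$\rho_j=\Lambda/\alpha_j-k\quad(j\in J),\qquad\Lambda>0,\qquad E=2-D.\tag{10}$$
For other parameters, $E$ can be made arbitrarily large.

Let $w_0$ and $w_j$, $j\in J$, be points with $|w_j-w_0|\le3r$. If $|J|=2$, assume also that $|w_1-w_2|\ge r^{1+2\varepsilon}$. Let $\mathcal E$ be the event that the following hold.

* $\operatorname{dist}(w_0,\gamma[0,1])\le2r$.
* Whenever $r^{1-\varepsilon}/2\le\Upsilon_t(w_0)\le r^{1-\varepsilon}$, we have $|\arg g_t'(w_0)+\lambda\log r|\le\varepsilon^{1/3}\log(1/r)$.
* For $j\in J$, we have $w_j\in H_1$, $\Upsilon_1(w_j)\ge r^{1+\varepsilon}$ and $r^{\alpha_j+\varepsilon}\le Y_1(w_j)\le r^{\alpha_j-\varepsilon}$.
* The numbers $|Z_1(w_j)|$, $j\in J$, lie in $[r^\varepsilon,r^{-\varepsilon}]$. So does $|Z_1(w_1)-Z_1(w_2)|$ if $|J|=2$.

**Lemma 3.2.** *For every choice of weights there is $\delta=\delta(\varepsilon)$, tending to zero with $\varepsilon$, such that $\mathbb P(\mathcal E)\le r^{E-\delta}$ for small $r$. This holds uniformly for $w_0$ in compact subsets of $\mathbb H$.*

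*Proof.* Write $\approx$ for equality up to a factor between $r^\delta$ and $r^{-\delta}$, where $\delta$ may change from line to line. Let $T$ be the first time at which
$$r^{1-\varepsilon}/2\le\Upsilon_T(w_0)\le r^{1-\varepsilon}\qquad\text{and}\qquad\sin\arg Z_T(w_0)\ge r^\varepsilon.$$

On $\mathcal E$, the process $\Upsilon_t(w_0)$ crosses this whole interval before time $1$. In the time parameter $-(\kappa/4)\log\Upsilon_t$, the angle $\theta=\arg Z_t(w_0)$ is a Brownian motion with drift $(1-4/\kappa)\cot\theta$, killed at $0$ and $\pi$ [20, Section 2.3]. In each time interval of length $r^{2\varepsilon}$, it is killed or leaves $\{\sin\theta<r^\varepsilon\}$ with conditional probability bounded below. Hence $\mathbb P(\mathcal E,\,T>1)$ decays faster than any power of $r$.

Let $\mathcal E'\in\mathcal F_T$ be the event that $T\le1$ and the condition on $\arg g'_t$ holds at $t=T$. Put $Y=Y_T(w_0)$. At time $T$, all the marked points lie deep inside a disk about $w_0$ that is contained in $H_T$. By distortion, the quantities $Y_T(w_j)$, $|Z_T^j|$, $|Z_T^1-Z_T^2|$ and $|Z_T^1-\bar Z_T^2|$ are all $\approx Y$, and $\Upsilon_T(w_j)\approx r$. On $\mathcal E$ we also have $\Upsilon_1(w_j)\approx r$. Since $\Delta(\rho_1)+\Delta(\rho_2)+\rho_1\rho_2/(2\kappa)=\Delta(\rho)$, the maximal inequality for (8) gives, on $\mathcal E'$,
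$$\mathbb P(\mathcal E\mid\mathcal F_T)\le Y^{e(\rho)}\,r^{-\sum\alpha_j\Delta(\rho_j)-\delta}.\tag{11}$$

Now use (7) at $w_0$ with $p=-\xi-k$. On $\mathcal E'$, the number $\log g_T'(w_0)$ differs from $\log Y-(1+i\lambda)\log r$ by at most $\delta\log(1/r)$. Therefore
$$\mathcal M_T\approx Y^{e(2\operatorname{Re}p)}\,r^{-\operatorname{Re}[2\Delta(p)(1+i\lambda)]}.$$
We have $2\operatorname{Re}p+k+2=-(\rho+k+2)$, so $e(2\operatorname{Re}p)=e(\rho)$. Also $\operatorname{Re}[2\Delta(p)(1+i\lambda)]=(c\Lambda^2/2-k^2)/(2\kappa)$. Thus the right side of (11) is at most $r^{E-\delta}\mathcal M_T$. The lemma follows from $\mathbb E[\mathcal M_T;\mathcal E']\le\mathcal M_0\le C$. ∎

*Proof of Theorem 1 given Proposition 3.1.* Let $z\in\Theta_J(\alpha,\lambda)$ lie in a fixed compact subset of $\mathbb H$, and let $r=2^{-n}$. Choose $w_0$ to be a nearest point to $z$ in $r\mathbb Z^2$. For $j\in J$, choose $w_j$ to be a nearest point in $r^{1+2\varepsilon}\mathbb Z^2$ to the point supplied by Lemma 2.1. By Lemmas 2.1 and 2.2 and distortion, $\mathcal E$ holds for these points for all large $n$.

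There are at most $Cr^{-2-8\varepsilon}$ choices of the points. By Lemma 3.2 and the Borel–Cantelli lemma, almost surely at most $r^{E-2-\delta-9\varepsilon}$ of them satisfy $\mathcal E$ for large $n$. Letting $\varepsilon\to0$, we see that the set is empty if $E>2$, and otherwise has dimension at most $2-E$. Now apply (10), the sentence following it, and Proposition 3.1. ∎

*Proof of Theorem 2.* Take $|J|=1$ and substitute $s=1-(1+i\lambda)/\alpha$. Admissibility becomes $|s|<1$, and (1) becomes $D/\alpha=1-\Psi(s)$. The function $\Psi$ increases strictly along rays from $0$, so the supremum is unchanged if we require $\Psi<1$.

By (3), we may take $u$ dyadic and replace the integral by $u$ times a sum over $x\in u\mathbb Z$, changing $\mathcal K$ slightly. For $w=f_1(x+iu)$, define $r,\alpha,\lambda$ by
$$r=\operatorname{dist}(w,\partial H_1),\qquad u=r^\alpha,\qquad\arg g_1'(w)=-\lambda\log r.$$
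The corresponding term is comparable to $u^{1-\operatorname{Re}(\tau s)}$. Hence $r^{-D}$ such terms contribute $u^{\Psi(s)-\operatorname{Re}(\tau s)}$. For a given $u$, the disks $B(w,r/4)$ have bounded overlap.

For the upper bound, fix $a>0$ and first consider the terms with $r\le u^a$. By (3), their parameters $(\alpha,\lambda)$ lie in a compact subset of $(0,\infty)\times\mathbb R$. Suppose they lie close to a given pair. By (5), $\arg g_t'(w)$ changes by $O(\sqrt\varepsilon)\log(1/r)$ after $\Upsilon_t(w)$ reaches $r^{1-\varepsilon}$. So $\mathcal E$ holds for that pair, with $w_0=w_1$ a point of a grid of mesh comparable to $r$ lying in $B(w,r/4)$. As in the preceding proof, there are eventually at most $r^{-D-\delta}$ such terms, and none if $D<0$ or the pair is not admissible. A finite cover of the parameter set gives the required bound.

If $\kappa\ne4$, then $f_1$ is Hölder continuous on bounded sets [25, Theorem 5.2]. For small $a$ there are then eventually no terms with $r>u^a$. If $\kappa=4$, there are at most $Cu^{-2a}$ of them, and (5) shows that they have $s=1+O(\sqrt a)$. They give the exponent $\operatorname{Re}\tau-1+O(\sqrt a)$. As $a\to0$ this does not exceed the supremum, because $\Psi(s)\uparrow1$ as $s\uparrow1$ along the real axis.

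For the lower bound, fix $s$ with $\Psi(s)<1$, and let $\varepsilon>0$. By Theorem 1, there is a subset of $\Theta_{\{1\}}(\alpha,\lambda)$ of dimension greater than $D-\varepsilon$, contained in some $\mathcal K$. By Frostman's lemma and Egorov's theorem, we may assume that the defining limits are uniform on it. For small $r$, it contains $r^{-D+\varepsilon}$ points at mutual distance at least $10r$.

Lemma 2.1 gives a point $w$ near each of them with $\Upsilon_1(w)=r^{1+o(1)}$ and $Y_1(w)=r^{\alpha+o(1)}$. Lemma 2.2 and (5) give $\arg g_1'(w)=-(\lambda+o(1))\log r$. At least $r^{-D+2\varepsilon}$ of these points have $Y_1(w)$ within a factor $2$ of the same dyadic $u$. Letting $\varepsilon\to0$ gives $\beta(\tau)\ge\operatorname{Re}(\tau s)-\Psi(s)$ for all $\tau$. It remains to let $s$ range over a countable dense set. ∎

## 4. Proof of Proposition 3.1

Fix admissible parameters with $D>0$, and use the weights (10).

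If $\kappa\le4$ and $J=\{1\}$, then $\Theta_J$ contains $\Theta_{\{1,2\}}$ for every value of $\alpha_2$. For $\kappa<4$, the choice $\alpha_2=\Lambda/k$ gives $\rho_2=0$ and leaves $D$ unchanged. For $\kappa=4$, the value $D$ is approached as $\alpha_2\to\infty$. By this remark and symmetry, we may assume that
$$J=\varnothing,\qquad\text{or}\quad J=\{1,2\},\qquad\text{or}\quad J=\{1\}\text{ and }\kappa>4.$$

Define
$$m=c-\frac\kappa{2\Lambda},\qquad\sigma_j=m\alpha_j-1\quad(j\in J).$$
We will construct times near which a time interval of length $y^2$ corresponds to the distance $y^m$ and to the harmonic measures $y^{1+\sigma_j}$. The costs of the past and of the future will be
$$I_-=\frac{k'^2(1-m)+\kappa m\Lambda/4+4-\kappa^2/8}{2\kappa},\qquad I_+=e(\rho)-m\sum_{j\in J}\alpha_j\Delta(\rho_j).$$
The Appendix checks that
$$m>0,\qquad\sigma_j=\frac{2+\rho_{3-j}}{\rho_j+k}>0,\qquad I:=I_-+I_+=2-mD.\tag{12}$$

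### 4.1. Main SLE estimates

In this subsection $M$ is large, and $\mathbb P$ denotes the law of $\sqrt\kappa B$ on $[0,M^2-1]$. A measurable set of paths contains a compact set of at least half its probability, so compactness in the next two lemmas needs no further comment.

For a path $V$, let $F(\zeta)$ be the value at time $M^2-1$ of the reverse flow
$$dZ_s=-\frac2{Z_s}\,ds-dV_s,\qquad Z_0=\zeta.$$

**Lemma 4.1.** *There are $\varepsilon(M)\to0$ and compact sets of paths $\mathcal A_M^-$, with $\mathbb P(\mathcal A_M^-)\ge M^{-I_--\varepsilon(M)}$, on which*
$$\big|\log F'(i)-(1-m(1+i\lambda))\log M\big|\le\varepsilon(M)\log M,$$
*and $F(i)$ is within hyperbolic distance $\varepsilon(M)\log M$ of $iM$.*

*Proof.* Start the flow at $i$, and write $Z_s=X_s+iY_s$ and $h_s=\partial_\zeta Z_s$. Then $d\log h_s=2Z_s^{-2}ds$ and $d\log Y_s=2|Z_s|^{-2}ds$. With $p=\xi-k'$, Itô's formula shows that
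$$\mathcal L_s=\big|h_s^{(k'^2-\xi^2)/(2\kappa)}Z_s^{-2p/\kappa}\big|\,Y_s^{-|p|^2/(2\kappa)}$$
is a local martingale. Weighting by it gives $V$ the drift $2\operatorname{Re}(p/Z_s)$. This drift is bounded, since $Y_s\ge1$, so the weigh&#8203;ting defines a probability measure $\mathbb P^*$.

Write $X/Y=\sinh v$ and use $\tau=\log Y$ as time. Under $\mathbb P^*$,
$$dv=-\big[(\operatorname{Re}\xi-\kappa/4)\tanh v+(\operatorname{Im}p)\operatorname{sech}v\big]d\tau+\sqrt{\kappa/2}\,dB^*_\tau,$$
where $B^*$ is a standard Brownian motion. Here $\operatorname{Re}\xi-\kappa/4=m\Lambda/2>0$. Comparison with a reflected Brownian motion with negative drift gives $v=o(\tau)$ almost surely. Since $ds=\frac12e^{2\tau}\cosh^2v\,d\tau$, both $\log Y_s$ and $\log Z_s$ equal $(\frac12+o(1))\log s$.

Under $\mathbb P^*$ we also have
$$d\log Z_s=-\frac\xi2\,d\log h_s-\frac{\bar p}2\,d\log Y_s+dQ_s,$$
where $Q$ is a complex local martingale with quadratic variation $O(\log Y_s)$. Thus $Q_s=o(\log s)$, and almost surely
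$$\frac{\log h_s}{\frac12\log s}\longrightarrow\chi:=-\frac{2+\bar p}\xi=\frac{\kappa/2-\bar\xi}\xi=1-m(1+i\lambda).$$
The last equality uses $\kappa/2=2\operatorname{Re}\xi-m\Lambda$.

Consequently, if $\varepsilon(M)\to0$ slowly enough, the event in the statement has $\mathbb P^*$-probability tending to one. On this event, the logarithm of $\mathcal L$ at the final time, divided by $\log M$, tends to
$$\frac{\operatorname{Re}[(k'^2-\xi^2)\chi]-|\xi-\kappa/2|^2+4}{2\kappa}=\frac{k'^2(1-m)+\kappa\operatorname{Re}\xi/2+4-\kappa^2/4}{2\kappa}=I_-.$$
Undoing the change of measure proves the lemma. ∎

For a path $W$ on $[0,M^2-1]$, let $G=g_{M^2-1}-W_{M^2-1}$, where $g$ is now the forward Loewner flow driven by $W$. Given $R\ge1$, put $S_1=[-R,-1/R]$ and $S_2=[1/R,R]$.

**Lemma 4.2.** *Suppose $J\ne\varnothing$. There are $R\ge1$, $\eta\in(0,1/R)$, $\varepsilon(M)\to0$ and compact sets of paths $\mathcal A_M^+$, with $\mathbb P(\mathcal A^+_M)\ge M^{-I_+-\varepsilon(M)}$, on which the following hold.*

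*(a) $\sup|W|\le RM$.*

*(b) For $j\in J$ and $x\in S_j$, the disk $B(x,\eta)$ does not meet the hull, $G(x)\in MS_j$, and*
$$|\log G'(x)+\sigma_j\log M|\le\varepsilon(M)\log M.$$

*(c) Every point of $\mathbb H\cap B(0,30R)$ outside the hull is mapped by $G$ to within distance $M^{1/2}$ of one of the points $G((-1)^j)$, $j\in J$.*

*Proof.* Let $\widehat W$ be the driving function of $\mathrm{SLE}_\kappa(\rho_1;\rho_2)$, with force points at $0^-$ and $0^+$. Omit the second force point if $J=\{1\}$. Write $\mathbb P^*$ for its law and $X^j_s$ for the positions of the force points relative to $\widehat W_s$.

By (10), $\rho_j>\kappa/2-2$ for $j\in J$. We use the following properties; see [21, Theorems 1.3 and 2.2] and [7, Lemma 15].

* The process is scale invariant, and is generated by a continuous curve that tends to infinity.
* For $j\in J$ and $s>0$, we have $X^j_s\ne0$. The curve after time $s$, mapped back to $\mathbb H$, does not meet the real line at or beyond $X_s^j$.
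* If $J=\{1\}$ and $\kappa>4$, this mapped curve eventually swallows every positive real number.

We take $W_s=\widehat W_{s_0+s}-\widehat W_{s_0}$. By scaling, we can first choose $R$ so that, for each $s$, with probability at least $9/10$,
$$\sup_{[0,s]}|\widehat W|\le R\sqrt s/4,\qquad 4/R\le|X_s^j|/\sqrt s\le R/4\quad(j\in J).$$
We apply this at $s=s_0+M^2-1$. Next we choose $s_0>0$ so that, with probability at least $9/10$, the points $x_j=X^j_{s_0}$ satisfy $|x_j|<1/R$.

The entire curve driven by $W$ stays at positive distance from the segment between $x_j$ and $(-1)^jR$. We can therefore choose $\eta$ so that the first assertion of (b) fails with probability at most $1/10$ in addition. By distortion, $G'(x)/G'(x_j)$ is bounded above and below on $S_j$ by random constants that do not depend on $M$. Also $|G(x)-G(x_j)|\le R$ on $S_j$, since $0<G'\le1$ there.

It remains to find the size of $G'(x_j)$. Let $\ell=\log M$ and $A_j=\int(X_s^j)^{-2}ds$, integrated over the time interval under consideration. Then $\log G'(x_j)=-2A_j$. Itô's formula gives
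$$d\log|X_s^j|=\frac{\rho_j+k}{(X_s^j)^2}\,ds-\frac{\rho_{3-j}}2\,d\log(X_s^2-X_s^1)-\frac{\sqrt\kappa\,dB_s^*}{X^j_s},$$
where the middle term is absent if $J=\{1\}$. By scaling, each logarithm in this equation increases by $\ell+O(1)$ in probability. The martingale term has quadratic variation $\kappa A_j$, so it is $o(A_j)+O(1)$. Hence, by (12),
$$\frac{2A_j}\ell\longrightarrow\frac{2+\rho_{3-j}}{\rho_j+k}=\sigma_j\qquad\text{in probability.}$$

For (c), let $s_*<\infty$ be a time after which the curve driven by $W$ stays outside $\overline{B(0,30R)}$. Join the given point vertically downward to the boundary of the domain. The image of this segment has diameter at most $CR$. It ends at a prime end located on $[-30R,30R]$ or on the curve before time $s_*$.

At time $s_*$, the images of all such prime ends lie in a bounded random interval. Afterward, the distance between two unswallowed real points on the same side of $W$ can only decrease. If $J=\{1\}$, all those on the right are swallowed by some finite time. Thus, for large $M$, (c) holds with a random constant in place of $M^{1/2}$.

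For a suitable $\varepsilon(M)$, properties (a)–(c) therefore hold with $\mathbb P^*$-probability at least $1/2$. We may require on the same event that $|x_j|=M^{o(1)}$, $|G(x_j)|\asymp M$ and $G'(x_j)=M^{-\sigma_j+o(1)}$. Given the $x_j$, the density of the law of $W$ with respect to $\mathbb P$ is the ratio of the final and initial values of (6), with weights $\rho_j$ at $x_j$. On our event this ratio is
$$M^{\rho/\kappa+\rho_1\rho_2/(2\kappa)-\sum\sigma_j\Delta(\rho_j)+o(1)}=M^{I_++o(1)}.$$
This gives the bound on $\mathbb P(\mathcal A_M^+)$. ∎

If $J=\varnothing$, then $I_+=0$ and we impose no condition on the future.

### 4.2. Deterministic lemmas

Let $M_n=n_0+n$, where $n_0$ is a large constant. Fix $y_0\le1/2$, and put
$$y_n=\frac{y_0}{M_1\cdots M_n},\qquad t_n^\pm=t\pm y_n^2.$$
Then $\log M_{n+1}\sim\log M_n$, and both $M_n$ and $C^n$ are $y_n^{-o(1)}$. By *centered coordinates at time $s$* we mean the coordinates $Z_s$.

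**Definition.** Let $t\in[1-3y_0^2,1-2y_0^2]$. For $n\ge1$, let $\mathcal P_n(t)$ be the event that, for both choices of sign, the path
$$s\longmapsto y_n^{-1}\big[U(t_n^\pm\pm y_n^2s)-U(t_n^\pm)\big],\qquad0\le s\le M_n^2-1,$$
belongs to $\mathcal A^\pm_{M_n}$. Let $\mathcal P_0(t)$ be the event that $|U-U(t_0^+)|\le y_0/(4R)$ on $[t_0^+,t+3y_0^2]$. If $J=\varnothing$, only the conditions with the minus sign are imposed. We call $t$ *perfect* if $\mathcal P_n(t)$ holds for all $n\ge0$.

In this subsection we use only that $U$ generates a curve and satisfies Lévy's modulus of continuity. The latter implies that the oscillation of $U$ on $[t_n^-,t_n^+]$ is at most $y_n^{1-o(1)}$. All error terms are uniform over perfect times.

**Lemma 4.3.** *Let $t$ be perfect and $z=\gamma(t)$. Then $z\in H_{t_n^-}$ for all $n$, the point $Z_{t_n^-}(z)$ is within hyperbolic distance $o(\log M_n)$ of $iy_n$, and*
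$$\Upsilon_{t_n^-}(z)=y_n^{m+o(1)},\qquad\lim_{r\to0}\frac{\vartheta(z,r)}{\log r}=\lambda.\tag{13}$$
*If $t$ and $t'$ are both perfect, then, as $|t-t'|\to0$,*
$$|\gamma(t)-\gamma(t')|\ge|t-t'|^{m/2+o(1)}.\tag{14}$$

*Proof.* Let $F_n$ be the map from centered coordinates at time $t_n^-$ to those at time $t_{n-1}^-$. After scaling by $y_n$, this is the map $F$ of Lemma 4.1 with $M=M_n$. Let $\mathcal B_n$ be the closed hyperbolic ball about $iy_n$ of radius $1+\varepsilon(M_{n+1})\log M_{n+1}$. By (3), throughout $\mathcal B_n$,
$$\log F_n'=\big(1-m(1+i\lambda)+o(1)\big)\log M_n.$$
In particular, $F_n(\mathcal B_n)$ has diameter at most $y_nM_n^{1-m+o(1)}$. Since $m>0$, this is much smaller than $\operatorname{Im}F_n(iy_n)=y_nM_n^{1+o(1)}$. Hence $F_n(\mathcal B_n)\subset\mathcal B_{n-1}$ if $n_0$ is large.

The compact sets $K_n=f_{t_n^-}(U(t_n^-)+\mathcal B_n)$ are therefore nested. The logarithm of the derivative of $f_{t_0^-}$ is bounded on $U(t_0^-)+\mathcal B_0$. By the chain rule,
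$$\log g'_{t_n^-}=\big(1-m(1+i\lambda)+o(1)\big)\log y_n\qquad\text{on }K_n.\tag{15}$$

Take $z^*\in\bigcap_nK_n$. By (15), $\Upsilon_{t_n^-}(z^*)=y_n^{m+o(1)}\to0$, so $z^*\in\gamma[0,t]$. On the other hand, $z^*\notin\gamma[0,t_n^-]$ for every $n$. Thus $z^*=z$, which proves the assertions about $Z_{t_n^-}(z)$ and $\Upsilon_{t_n^-}(z)$.

Let $s$ be the first time that the curve is at distance $r$ from $z$. Then $s\in[t_n^-,t_{n+1}^-]$ for some $n$ with $r=y_n^{m+o(1)}$. By (15) and (5), $\arg g_s'(z)=-(m\lambda+o(1))\log y_n$. Lemma 2.2 now gives the limit in (13).

Finally, if $y_n^2\le t-t'<y_{n-1}^2$, then $\gamma(t')\notin H_{t_n^-}$. Hence $|\gamma(t')-z|\ge\Upsilon_{t_n^-}(z)/2$, which gives (14). ∎

**Lemma 4.4.** *If $t$ is perfect and $J\neq\varnothing$, then $z=\gamma(t)$ belongs to $\Theta_J(\alpha,\lambda)$.*

*Proof.* In centered coordinates at time $t_n^+$, call a disk a *$j$-disk of level $n$* if its center is in $y_nS_j$ and its radius is $\eta y_n/2$.

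By Lemma 4.2(b) and distortion, the flow from time $t_n^+$ to time $t_{n-1}^+$ carries such a disk into a $j$-disk of level $n-1$. It multiplies imaginary parts in the disk by $M_n^{-\sigma_j+o(1)}$. By $\mathcal P_0(t)$, points in a $j$-disk of level $0$ satisfy $(-1)^jX_s\ge y_0/(4R)$ until time $1$. Thus, if $Z_{t_n^+}(w)\in\mathbb H$ lies in a $j$-disk of level $n$, then $w\in H_1$ and
$$(-1)^jX_1(w)\ge\frac{y_0}{4R},\qquad Y_1(w)=Y_{t_n^+}(w)\,y_n^{\sigma_j+o(1)}.\tag{16}$$

Given a small $r$, let $N$ be maximal with $\Upsilon_{t_N^-}(z)\ge8r$. Then $r=y_N^{m+o(1)}$. By Lemma 4.3 and distortion, $|Z_{t_N^-}|\le y_N^{1-o(1)}$ on $B(z,r)$. By (4), the same bound holds for $|Z_t|$ on $B(z,r)\cap H_t$. Choose $n$ with $y_n=y_N^{1+o(1)}$ such that $|Z_t|\le y_n$ on this set.

Summing Lemma 4.2(a) over the levels beyond $n$ gives $|U-U_t|\le2Ry_n$ on $[t,t_n^+]$. So, by (4) again, $|Z_{t_n^+}|<30Ry_n$ on $B(z,r)\cap H_{t_n^+}$. By Lemma 4.2(c), at time $t_{n-1}^+$ every remaining point of $B(z,r)$ lies in a $j$-disk of level $n-1$ for some $j\in J$. Now (16) shows that $z\ne\gamma(1)$, and that
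$$u_j^*(r)\le y_n^{1+\sigma_j+o(1)}=r^{\alpha_j+o(1)},\qquad j\in J.$$

For the opposite inequality, take any large $n$, and let $w$ be the point with
$$Z_{t_n^+}(w)=y_n\big((-1)^j+i\eta/4\big).$$
By (16), $w$ is on side $j$ and $Y_1(w)=y_n^{1+\sigma_j+o(1)}$. At the earlier time $t_n^-$, we have $Y_{t_n^-}(w)\ge\eta y_n/4$, and (4) gives $|Z_{t_n^-}(w)|\le y_n^{1-o(1)}$. The hyperbolic distance from $w$ to $z$ in $H_{t_n^-}$ is therefore $o(\log(1/y_n))$. By (3) and (13), $|w-z|\le y_n^{m+o(1)}$.

This gives $u_j^*(r)\ge r^{\alpha_j+o(1)}$. Lemma 2.1 and (13) complete the proof. ∎

### 4.3. The second moment estimate

We now show that there are many perfect times. This is the only place where two points are considered together.

**Lemma 4.5.** *If $0<a<1-I/2$, then with positive probability the set of perfect times has Hausdorff dimension at least $a$.*

*Proof.* Let $\mathcal T_n$ be the set of $t$ for which $\mathcal P_0(t),\dots,\mathcal P_n(t)$ all hold. Since the sets $\mathcal A_M^\pm$ are compact, the $\mathcal T_n$ form a decreasing sequence of compact sets.

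For $i\ge1$, the event $\mathcal P_i(t)$ depends only on the increments of $U$ within the two intervals that make up $\{s:y_i^2\le|s-t|\le y_{i-1}^2\}$. So the events $\mathcal P_i(t)$, $i\geq0$, are independent, and their probabilities do not depend on $t$. By Lemmas 4.1 and 4.2,
$$\pi_n:=\mathbb P(t\in\mathcal T_n)\ge y_n^{I+o(1)},\qquad\pi_{n-2}/\pi_n\le y_n^{-o(1)}.$$
In particular, $I\ge0$.

Suppose that $2y_l^2<|t-t'|\le2y_{l-1}^2$, where $2\le l\le n$. Consider the three families of events
$$\{\mathcal P_i(t):i\le l-2\},\qquad\{\mathcal P_i(t):i>l\},\qquad\{\mathcal P_i(t'):i>l\}.$$
They depend on increments in disjoint sets of times. Hence
$$\frac{\mathbb P(t,t'\in\mathcal T_n)}{\pi_n^2}\le\frac{\pi_{l-2}}{\pi_l^2}\le y_l^{-I-o(1)}.$$
If $|t-t'|\le2y_n^2$, the left side is at most $1/\pi_n$. If $|t-t'|>2y_1^2$, it is at most $1/\pi_1^2$. Thus, for every $\varepsilon>0$, it is bounded by $C|t-t'|^{-I/2-\varepsilon}$, uniformly in $n$.

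Let $\mu_n(dt)=\pi_n^{-1}1\{t\in\mathcal T_n\}\,dt$. Its total mass has mean $y_0^2$ and bounded second moment, and
$$\sup_n\mathbb E\iint\frac{\mu_n(dt)\,\mu_n(dt')}{|t-t'|^a}<\infty.$$
By the Paley–Zygmund and Markov inequalities, with positive probability some subsequence of $(\mu_n)$ has mass bounded below and bounded $a$-energy. A weak limit of this subsequence is a nonzero measure of finite $a$-energy supported on $\bigcap_n\mathcal T_n$. ∎

*Proof of Proposition 3.1.* By (12), $1-I/2=mD/2>0$. Fix $0<a<mD/2$ and apply Lemma 4.5 with $y_0=2^{-l}$, $l\ge1$.

By scaling, the resulting events have the same positive probability. The $l$th one depends only on the increments of $U$ within distance $4^{1-l}$ of time $1$. The event that infinitely many of them occur thus has positive probability, and belongs to the germ $\sigma$-field of these increments at time $1$. By Blumenthal's zero–one law, it has probability one.

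So, almost surely, for some $y_0$ the perfect times form a set of dimension at least $a$. By Lemmas 4.3 and 4.4, its image under $\gamma$ lies in $\Theta_J(\alpha,\lambda)\cup\{\gamma(1)\}$. By (14), the inverse of $\gamma$ on this image is Hölder continuous of every order less than $2/m$. Hence the image has dimension at least $2a/m$. Letting $a\uparrow mD/2$ completes the proof. ∎

## Appendix: The exponents

Let $\Sigma=\sum_{j\in J}1/\alpha_j$. Take $\rho_j=L/\alpha_j-k$ for $j\in J$, where $L>0$. Since $\kappa+2k=4$, we have $c\Lambda=\rho+4=\Sigma L+\kappa_J$. Also $\Delta(\rho_j)=(L^2/\alpha_j^2-k^2)/(4\kappa)$. Thus (9) becomes
$$2\kappa E=\frac{(\Sigma L+\kappa_J)^2}{2c}-\frac{\Sigma L^2}2-k^2+\frac{k^2}2\sum_{j\in J}\alpha_j.$$
Note that $\kappa_J>0$. If $\Sigma\ge c$, the right side tends to infinity with $L$. If $\Sigma<c$, take $L=\kappa_J/(c-\Sigma)$. Then $\Lambda=L$, and the first two terms add up to $\kappa_J^2/(2(c-\Sigma))$. Since $b=2+k^2/(2\kappa)$, this gives $E=2-D$ and proves (10).

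With these weights,
$$m\Lambda=c\Lambda-\kappa/2=\rho+k+2.$$
For $j\in J$ we have $\alpha_j=\Lambda/(\rho_j+k)$, and hence
$$\sigma_j=\frac{m\Lambda}{\rho_j+k}-1=\frac{2+\rho_{3-j}}{\rho_j+k}.$$
This is positive, because each weight is either zero or greater than $-k>-2$. It follows that $m>0$ when $J\ne\varnothing$. If $J=\varnothing$, then $m\Lambda=4-\kappa/2$, which is positive for $\kappa<8$.

Finally, $2\kappa e(\rho)=(m^2\Lambda^2-(k+2)^2)/2$. We also have
$$4-\frac{\kappa^2}8-\frac{(k+2)^2}2=-k^2,\qquad\frac{m^2\Lambda^2}2+\frac{\kappa m\Lambda}4=\frac{mc\Lambda^2}2,\qquad k'^2-k^2=4\kappa.$$
Therefore
$$2\kappa(I_-+I_+)=k'^2(1-m)-k^2+\frac{mc\Lambda^2}2-2\kappa m\sum_{j\in J}\alpha_j\Delta(\rho_j)=4\kappa(1-m)+2\kappa mE.$$
Thus $I=2-m(2-E)=2-mD$, which completes the proof of (12).
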